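\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\CUT}{CUT}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A Cut Substitution Theorem and\\ Nearly Optimal $K_4$-Free Pseudorandom Graphs}
\author{Claude}
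\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Alon \cite{Alon94} constructed triangle-free $d$-regular graphs on $n$ vertices, of density $d/n=\Theta(n^{-1/3})$, whose nontrivial eigenvalues are all $O(\sqrt d)$. A $K_t$-free graph with such eigenvalues has density $O(n^{-1/(2t-3)})$, so his graphs are as dense as possible. Whether this exponent is attained for any $t\ge4$ is a long-standing question.

Alon and Krivelevich \cite{AK97}, and Bishnoi, Ihringer and Pepe \cite{BIP20}, used orthogonality over finite fields to reach the densities $n^{-1/(t-2)}$ and $n^{-1/(t-1)}$. For $K_4$, these graphs are no denser than the triangle-free ones.

In this paper we determine the exponent for $K_4$. We construct $K_4$-free graphs with nontrivial eigenvalues $O(\sqrt d)$ and density $\Theta(n^{-1/5}(\log n)^{-4/5})$, which is optimal up to the logarithmic factor. The construction resembles, in reverse, the regularity lemma of Oveis Gharan and Trevisan \cite{OT15}: we start from a sum of cut matrices, and replace each term by a piece of a sparse graph of threshold rank one.

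By a separate algebraic argument, we also obtain $K_t$-free graphs with nontrivial eigenvalues $O(\sqrt d)$ and density $\Theta(n^{-1/t})$ for every $t$.
\end{abstract}

\section{Introduction}

Alon \cite{Alon94} showed that a graph can be dense, have optimal spectral expansion, and still contain no triangle. An {\em $(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices in which every adjacency eigenvalue except the first has absolute value at most $\lambda$. If $d\le n/2$ then $\lambda=\Omega(\sqrt d)$, and graphs with $\lambda=O(\sqrt d)$ are called {\em optimally pseudorandom}. Alon's graphs are optimally pseudorandom and have density $d/n=\Theta(n^{-1/3})$.

Sudakov, Szab\'o and Vu \cite{SSV05} proved that, for a small constant $c=c(t)>0$, the condition
\begin{equation}\label{eq:ssv}
\lambda\le c\,d^{t-1}/n^{t-2}
\end{equation}
forces a copy of $K_t$, and even an analogue of Tur\'an's theorem. In particular, an optimally pseudorandom $K_t$-free graph has density $O(n^{-1/(2t-3)})$. It has been conjectured that \eqref{eq:ssv} is the true boundary for containing $K_t$ (see \cite{SSV05,KS06} and \cite[Section 1.2]{CFZ14}). Alon's construction confirms this for $t=3$. The next case asks for $K_4$-free graphs of density $\Omega(n^{-1/5})$. It is Problem 3.1 in Conlon's recent survey \cite{Conlon26}, where it is stated for jumbled graphs.

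Alon and Krivelevich \cite{AK97} constructed optimally pseudorandom $K_t$-free graphs of density $\Theta(n^{-1/(t-2)})$. Bishnoi, Ihringer and Pepe \cite{BIP20} improved this to $\Theta(n^{-1/(t-1)})$, which is the best previous bound that we know of. Mubayi and Verstra\"ete \cite{MV24} showed that graphs of the conjectured density would determine off-diagonal Ramsey numbers up to logarithmic factors. Mattheus and Verstra\"ete \cite{MaV24} later obtained that conclusion for $K_4$ from graphs that are not optimally pseudorandom, so their work leaves the spectral question open.

In this paper we prove that $1/5$ is the correct exponent for $K_4$. Our graphs are optimally pseudorandom and have density $\Theta(n^{-1/5}(\log n)^{-4/5})$ (Theorem~\ref{thm:k4}). They fall short of the upper bound by a factor $O((\log n)^{4/5})$, and we do not decide whether this factor can be removed.

A related result is the weak regularity lemma of Oveis Gharan and Trevisan \cite{OT15}, which extends that of Frieze and Kannan \cite{FK99} to sparse graphs with few large eigenvalues. Their idea is to split the adjacency matrix at an eigenvalue threshold. The part below the threshold has small norm, and so it has little effect on any cut. The part above the threshold is approximated by a short sum of {\em cut matrices}, that is, weighted complete bipartite graphs. Thus a sparse graph can be exchanged for a sum of cut matrices.

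We make a similar exchange in the opposite direction. We write the complete graph as a sum of cut matrices arranged in $O(\log n)$ levels. We then replace each cut matrix by the corresponding piece of a sparse graph that has only one large eigenvalue. These sparse graphs all have the same part above the threshold, so {\em each level may use a different one}, and the result is still pseudorandom (Theorem~\ref{thm:subst}).

This freedom is what removes the cliques. Our sparse graphs are covers of the complete graph on $\F_{r^4}$, of the kind introduced by Mathon \cite{Mathon87}, and each of them carries an integer parameter. An algebraic identity shows that, in any $K_4$ formed from their edges, the three perfect matchings have the same sum of parameters. We let the parameter be the level of the cut, and then the three sums are never all equal.

Several ingredients have earlier sources. Degenerate cliques in an algebraic graph are also destroyed by bipartitions in \cite{Conlon17,MaV24}. There one works with edge-disjoint large cliques, each of which can be split on its own, whereas here every edge lies in many. Our levels are the classical colouring of binary strings by their first differing bit. To keep the number of levels out of the eigenvalue bound, we use the random paving method of Bourgain and Tzafriri \cite{BT91}, in the form given by Tropp \cite{Tropp08}.

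\begin{table}[htb]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|}
\hline
Reference & $K_4$-free & $K_t$-free\\
\hline
\cite{AK97} & $n^{-1/2}$ & $n^{-1/(t-2)}$\\
\cite{BIP20} & $n^{-1/3}$ & $n^{-1/(t-1)}$\\
\hline
this paper & $n^{-1/5}(\log n)^{-4/5}$ & $n^{-1/t}$\\
\hline
upper bound from \eqref{eq:ssv} & $n^{-1/5}$ & $n^{-1/(2t-3)}$\\
\hline
\end{tabular}
\caption{Densities of optimally pseudorandom clique-free graphs, up to constant factors.}
\label{tab:comp}
\end{table}

Table~\ref{tab:comp} lists the old and new bounds. Our entry in the last column comes from a second, purely algebraic construction. It improves the exponent of \cite{BIP20} for every $t\ge5$ as well, but it does not reach the conjectured one.

\section{Statement of Results}

\subsection{Notations}

We write $\norm{\cdot}$ for the operator norm and $J$ for an all-ones matrix. For vertex sets $S,T$, the cut matrix $\CUT(S,T)$ has entry $1$ on $S\times T$ and $0$ elsewhere. The threshold rank of a $d$-regular graph at $\delta<1$ is the number of its eigenvalues of absolute value greater than $\delta d$. So the graphs of threshold rank one are the $(n,d,\delta d)$-graphs, and their part above the threshold is $\frac dn\CUT(V,V)$, where $V$ is the vertex set.

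Let $U$ and $Z$ be sets with $|U|=Q\ge2$ and $|Z|=M$. The sets $\{u\}\times Z$ are the {\em fibers} of $U\times Z$. We view a matrix $R$ indexed by $U\times Z$ as an array of $M\times M$ blocks $R(u,v)$. For $S,T\subseteq U$, the matrix $R[S,T]$ keeps the blocks with $u\in S$ and $v\in T$, and is zero elsewhere. Note that $\norm{R[S,T]}\le\norm R$.

\begin{definition}[Lifts]
A {\em lift} is a graph on $U\times Z$ in which every fiber is an independent set and every two fibers are joined by a perfect matching. Let $B$ be the matrix with $B(u,u)=0$ and $B(u,v)=J/M$ for $u\ne v$. The {\em remainder} of a lift with adjacency matrix $A$ is $A-B$.
\end{definition}

Let $w:U\to\{0,1\}^L$. For a nonempty binary word $x$ of length at most $L$, let $U_x$ be the set of $u$ such that $w(u)$ begins with $x$, and let $x'$ be $x$ with its last bit flipped. If $w$ is injective, the {\em level} $\ell(u,v)\in\{1,\ldots,L\}$ of a pair $u\ne v$ is the first position in which $w(u)$ and $w(v)$ differ. Sorting the pairs by level gives the cut decomposition
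\begin{equation}\label{eq:cuts}
B=\frac1M\sum_{i=1}^L\ \sum_{x\in\{0,1\}^i}\CUT(U_x\times Z,\;U_{x'}\times Z).
\end{equation}

\begin{definition}[Substitution]
Given lifts $G_1,\ldots,G_L$ on $U\times Z$ and an injective map $w:U\to\{0,1\}^L$, let $G_w$ be the lift that joins the fibers of $u$ and $v$ by the matching that joins them in $G_{\ell(u,v)}$.
\end{definition}

\subsection{Cut Substitution Theorem}

All the spectral information about our $K_4$-free graphs comes from the next theorem.

\begin{theorem}\label{thm:subst}
Let $G_1,\ldots,G_L$ be lifts on $U\times Z$ whose remainders have norm at most $\sqrt Q$.
\begin{enumerate}
\item[(a)] For every injective $w$, the graph $G_w$ is a $(QM,\,Q-1,\,L\sqrt Q)$-graph.
\item[(b)] Suppose that $Q$ exceeds an absolute constant, $M\le Q$ and $L=\lceil3\log_2Q\rceil$. Then, with probability at least $1-1/Q$, a uniformly random map $w$ is injective and $G_w$ is a $(QM,\,Q-1,\,600\sqrt Q)$-graph.
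\end{enumerate}
\end{theorem}

\subsection{Applications to Clique-Free Graphs}

Our main result follows by applying Theorem~\ref{thm:subst} to suitable algebraic lifts.

\begin{theorem}\label{thm:k4}
For every sufficiently large $N$ there is a $K_4$-free $(n,d,\lambda)$-graph with
\[
n=\Theta(N),\qquad d=\Theta\big((n/\log n)^{4/5}\big),\qquad \lambda=O(\sqrt d).
\]
A $K_4$-free graph with the same $n$ and $d$, and with $\lambda=O(\sqrt d\log n)$, can be constructed deterministically in time polynomial in $N$.
\end{theorem}

\begin{corollary}
For $t=4$, condition \eqref{eq:ssv} is sharp up to a factor $O(\log^2n)$. Moreover, there are arbitrarily large $K_4$-free graphs with $p=\Theta(n^{-1/5}(\log n)^{-4/5})$ that are $(p,O(\sqrt{pn}))$-jumbled, meaning that
$\big|e(S,T)-p|S||T|\big|\le O(\sqrt{pn})\sqrt{|S||T|}$ for all vertex sets $S,T$.
\end{corollary}
\begin{proof}
In Theorem~\ref{thm:k4} we have $d^{5/2}=\Theta(n^2/\log^2n)$, so $\lambda=O(\log^2n)\cdot d^3/n^2$. The second statement is the expander mixing lemma with $p=d/n$.
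\end{proof}

\begin{corollary}
There are $K_4$-free graphs with arbitrarily many edges in which every cut has at most $|E|/2+O(|E|^{7/9}(\log|E|)^{2/9})$ edges.
\end{corollary}
\begin{proof}
A cut in an $(n,d,\lambda)$-graph has at most $|E|/2+\lambda n/4$ edges. In Theorem~\ref{thm:k4}, $|E|=\Theta(d^{9/4}\log d)$ and $\lambda n=O(d^{7/4}\log d)$.
\end{proof}

The next corollary gives a constructive lower bound of $s^{5/3-o(1)}$ for the Ramsey number $R(4,s)$. For comparison, the construction of Kostochka, Pudl\'ak and R\"odl \cite{KPR10} gives $\Omega(s^{8/5})$.

\begin{corollary}
A $K_4$-free graph on $n=\Theta(N)$ vertices with independence number $O(n^{3/5}(\log n)^{7/5})$ can be constructed deterministically in time polynomial in $N$.
\end{corollary}
\begin{proof}
An independent set in an $(n,d,\lambda)$-graph has at most $\lambda n/d$ vertices. Apply this to the second graph of Theorem~\ref{thm:k4}.
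\end{proof}

For larger cliques we prove the following.

\begin{theorem}\label{thm:kt}
For every fixed $t\ge3$ and every sufficiently large power of two $q$, there is a $K_t$-free $(n,d,\lambda)$-graph with $n=\Theta(q^t)$, $d/n=\Theta(1/q)$ and $\lambda\le(\lceil t/2\rceil+1)\sqrt d$.
\end{theorem}

\section{Substituting Sparse Graphs for Cut Matrices}

This section contains the proof of Theorem~\ref{thm:subst}. We first check that the remainder of a lift controls its nontrivial eigenvalues.

\begin{lemma}\label{lem:remainder}
Let $G$ be a lift with adjacency matrix $A$ and remainder $R$. Let $W$ be the space of functions that sum to zero on every fiber. Then $\norm R$ is the norm of $A$ on $W$, and $G$ is a $(QM,\,Q-1,\,\max\{1,\norm R\})$-graph. Every block of $R$ has norm at most $1$.
\end{lemma}
\begin{proof}
The space $W^\perp$ consists of the functions that are constant on fibers. On it, $A$ and $B$ both act as the adjacency matrix of $K_Q$, which has the simple eigenvalue $Q-1$ and otherwise the eigenvalue $-1$. Since $A$ is symmetric it preserves $W$, and $B$ vanishes on $W$. So $R$ is zero on $W^\perp$ and equals $A$ on $W$. Finally, the diagonal blocks of $R$ are zero, and every other block has the form $P-J/M=P(I-J/M)$ for a permutation matrix $P$.
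\end{proof}

The decomposition \eqref{eq:cuts} has many terms, but the errors made within one level do not accumulate.

\begin{lemma}\label{lem:levels}
Let $R_i$ be the remainder of $G_i$, and let $R_w$ be the remainder of $G_w$. Then
\[
\norm{R_w}\le\sum_{i=1}^L\ \max_{x\in\{0,1\}^i}\norm{R_i[U_x,U_{x'}]}.
\]
\end{lemma}
\begin{proof}
The matrix $B$ is the same for all lifts, so $R_w=\sum_{i=1}^L\sum_{x\in\{0,1\}^i}R_i[U_x,U_{x'}]$. For fixed $i$, the terms of the inner sum occupy pairwise disjoint sets of rows and pairwise disjoint sets of columns. Hence the norm of the inner sum is the largest norm of one of its terms.
\end{proof}

This is enough for part (a). For part (b) we show that, when $w$ is random, the contribution of level $i$ decays with $i$. Following \cite{BT91,Tropp08}, we bound a moment for very small random sets, and then extrapolate, using the fact that the moment is a polynomial in the sampling probability. We need two tools.

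\begin{theorem}[Matrix Chernoff bound {\cite[Theorem 1.1]{Tropp12}}]\label{thm:chernoff}
Let $X_1,X_2,\ldots$ be finitely many independent random positive semidefinite $n\times n$ matrices, and let $b>0$. Suppose that $\norm{X_j}\le b$ for all $j$, and that $\|\sum_j\E X_j\|\le b$. Then for every $h\ge e$,
\[
\mathbb P\Big[\,\big\|\textstyle\sum_jX_j\big\|\ge hb\,\Big]\le n\,(e/h)^h.
\]
\end{theorem}

\begin{lemma}\label{lem:coeff}
Let $D\ge1$. If a polynomial of degree at most $D$ has absolute value at most $1$ on $[0,1]$, then each of its coefficients has absolute value at most $11^D$.
\end{lemma}
\begin{proof}
Interpolate at the points $j/D$, for $0\le j\le D$. The coefficients of the Lagrange polynomial $\prod_{i\ne j}\frac{Dz-i}{j-i}$ have total absolute value at most $\frac{(2D)^D}{j!(D-j)!}$. Summing over $j$ gives $(4D)^D/D!\le(4e)^D\le11^D$.
\end{proof}

\begin{proposition}\label{prop:paving}
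Let $Q$ be sufficiently large, $M\le Q$, $n=QM$ and $L=\lceil3\log_2Q\rceil$. Let $R$ be a real symmetric matrix indexed by $U\times Z$, with $\norm R\le\sqrt Q$ and with all blocks of norm at most $1$. Let $0\le\rho\le1/2$. Put each $u\in U$, independently, in $S$ with probability $\rho$, in $T$ with probability $\rho$, and in neither set with probability $1-2\rho$. Then
\[
\mathbb P\Big[\norm{R[S,T]}>90\max\{\rho^{1/4},1/L\}\sqrt Q\Big]\le n\,8^{-L}.
\]
\end{proposition}
\begin{proof}
Let $\rho_0:=L^{-4}$, and define
\[
g(\rho):=\frac1{nQ^L}\,\E\,\trace\Big[\big(R[S,T]\,R[S,T]^\top\big)^L\Big].
\]
Since $\norm{R[S,T]}^2\le Q$, we have $0\le g\le1$ on $[0,1/2]$.

The trace expands as a sum over sequences $u_1,v_1,\ldots,u_L,v_L$ in $U$. Each term is a constant times the indicator of the event that all $u_j$ lie in $S$ and all $v_j$ lie in $T$. This event is impossible if some $u_i$ equals some $v_j$. Otherwise its probability is $\rho^k$, where $k$ is the number of distinct elements of the sequence. Therefore
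\[
g(\rho)=\sum_{j=0}^{2L}c_j\rho^j
\]
for coefficients $c_j$ that do not depend on $\rho$.

\begin{claim}\label{cl:small}
For $0\le\rho\le\rho_0$ we have $g(\rho)\le3^L\rho_0^{L/2}$.
\end{claim}
\begin{proof}
Let $b:=2\rho_0Q$. By the scalar Chernoff bound, $|T|\le b$ except with probability at most $\exp(-\rho_0Q/3)$. Condition on such a set $T$. The elements of $U\setminus T$ now lie in $S$ independently, each with probability $\rho/(1-\rho)\le2\rho_0$. Write
\[
R[S,T]^\top R[S,T]=\sum_{u\notin T}X_u,\qquad X_u:={\bf 1}_{u\in S}\cdot R[\{u\},T]^\top R[\{u\},T].
\]
We have
\[
\norm{X_u}\le\Big\|\sum_{v\in T}R(u,v)R(u,v)^\top\Big\|\le|T|\le b,
\qquad
\Big\|\sum_{u\notin T}\E X_u\Big\|\le2\rho_0\norm{R[U\setminus T,T]}^2\le b.
\]
Apply Theorem~\ref{thm:chernoff} with $h=L^2$, so that $hb=2\rho_0^{1/2}Q$. Removing the conditioning, we find that $\norm{R[S,T]}^2\le2\rho_0^{1/2}Q$ except with probability at most
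\[
\exp\big(-Q/(3L^4)\big)+Q^2(e/L^2)^{L^2}\le L^{-2L}=\rho_0^{L/2}.
\]
The inequality holds for large $Q$ because $L=\Theta(\log Q)$. In the exceptional case we use $\norm{R[S,T]}^2\le Q$. Hence $g(\rho)\le(2^L+1)\rho_0^{L/2}\le3^L\rho_0^{L/2}$.
\end{proof}

Apply Lemma~\ref{lem:coeff}, with $D=2L$, to the polynomials $g(z/2)$ and $g(\rho_0z)/(3^L\rho_0^{L/2})$. This gives
\[
|c_j|\le121^L\,2^j\le484^L\qquad\text{and}\qquad|c_j|\le363^L\rho_0^{L/2-j}.
\]
Let $\rho_0\le\rho\le1/2$. We use the first bound for $j>L/2$ and the second for $j\le L/2$. In both cases $|c_j|\rho^j\le484^L\rho^{L/2}$. Since $(2L+1)484^L\le1000^L$, this and Claim~\ref{cl:small} show that
\[
g(\rho)\le1000^L\max\{\rho,\rho_0\}^{L/2}\qquad\text{for all }0\le\rho\le1/2.
\]
Finally, $\E\norm{R[S,T]}^{2L}\le nQ^Lg(\rho)$. By Markov's inequality, the probability in the proposition is at most $n(1000/90^2)^L\le n\,8^{-L}$.
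\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subst}]
Part (a) follows from Lemmas~\ref{lem:remainder} and~\ref{lem:levels}, since $\norm{R_i[U_x,U_{x'}]}\le\sqrt Q$.

For part (b), fix a word $x$ of length $i$. The pair $(U_x,U_{x'})$ is distributed as the pair $(S,T)$ of Proposition~\ref{prop:paving} with $\rho=2^{-i}$. There are fewer than $2^{L+1}$ words. So, except with probability at most $2^{L+1}Q^28^{-L}\le2Q^{-4}$, we have
\[
\norm{R_i[U_x,U_{x'}]}\le90\,(2^{-i/4}+1/L)\sqrt Q\qquad\text{for all $i$ and all }x\in\{0,1\}^i.
\]
The probability that $w$ is not injective is at most $\binom Q22^{-L}\le1/(2Q)$. If neither bad event occurs, Lemma~\ref{lem:levels} gives
\[
\norm{R_w}\le90\Big(\frac1{2^{1/4}-1}+1\Big)\sqrt Q\le600\sqrt Q,
\]
and the theorem follows from Lemma~\ref{lem:remainder}.
\end{proof}

\section{Nearly Optimal $K_4$-Free Graphs}

We now prove Theorem~\ref{thm:k4}. Fix an odd prime $r$ and a divisor $m$ of $r^2+1$, and set
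\[
Q:=r^4,\qquad M:=(r+1)m,\qquad U:=\F_Q,\qquad Z:=\Z_M.
\]
Then $M$ divides $(r+1)(r^2+1)=(Q-1)/(r-1)$, and in particular $M\le Q$. Let $\gamma$ be a generator of $\F_Q^*$, and let $\ind:\F_Q^*\to\Z_M$ be the surjective homomorphism $\gamma^k\mapsto k\bmod M$. The subgroup $\F_r^*$ is generated by $\gamma^{(r+1)(r^2+1)}$, so
\begin{equation}\label{eq:subfield}
\ind(z)=0\qquad\text{for all }z\in\F_r^*.
\end{equation}
For an integer $i$, let $G_i$ be the graph on $\F_Q\times\Z_M$ in which
\begin{equation}\label{eq:edge}
(u,a)\sim(v,b)\quad\Longleftrightarrow\quad u\ne v\ \text{ and }\ a+b+\ind(u-v)=(r+1)\,i\ \text{ in }\Z_M.
\end{equation}
This relation is symmetric because $\ind(-1)=0$. Given $u\ne v$ and $a$, exactly one $b$ satisfies it, so $G_i$ is a lift. Its spectrum is found by the usual Gauss sum computation for Mathon's covers.

\begin{lemma}\label{lem:gauss}
The remainder of $G_i$ has norm at most $\sqrt Q$.
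\end{lemma}
\begin{proof}
Let $\zeta$ be a primitive complex $M$-th root of unity. For $j\in\Z_M$, let $W_j$ be the space of functions of the form $F(v,b)=f(v)\zeta^{jb}$. Over $\mathbb C$, the space $W$ of Lemma~\ref{lem:remainder} is the orthogonal sum of the $W_j$ with $j\ne0$. For $F\in W_j$ with $j\neq0$, the adjacency matrix $A$ of $G_i$ satisfies
\[
(AF)(u,a)=\zeta^{j(r+1)i}\,\zeta^{-ja}\sum_{v\ne u}\chi(u-v)f(v),
\]
where $\chi(z):=\zeta^{-j\ind(z)}$ is a nontrivial character of $\F_Q^*$. Convolution with $\chi$ is diagonalized by the additive characters of $\F_Q$. Its eigenvalues are Gauss sums, of modulus $0$ or $\sqrt Q$. Thus $A$ maps $W_j$ into $W_{-j}$ with norm at most $\sqrt Q$. The spaces $W_{-j}$ are mutually orthogonal, so the same bound holds on $W$.
\end{proof}

The next two lemmas describe the copies of $K_4$ that can be formed from edges of the graphs $G_i$. The first is a classical fact: the $(r+1)$-st powers in $\F_{r^4}$ form the cone over an elliptic quadric, which has no three collinear points.

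\begin{lemma}\label{lem:ovoid}
If $z$ and $1+z$ are both $(r+1)$-st powers in $\F_Q^*$, then $z\in\F_r$.
\end{lemma}
\begin{proof}
Write $\bar y:=y^{r^2}$. If $y=\gamma^{(r+1)k}$, then $y\bar y=\gamma^{(r+1)(r^2+1)k}\in\F_r$. So both $z\bar z$ and
\[
z+\bar z=(1+z)(1+\bar z)-z\bar z-1
\]
lie in $\F_r$. Hence $z$ is a root of a monic quadratic over $\F_r$. It follows that $z\in\F_{r^2}$, that is, $\bar z=z$. Then $2z=z+\bar z\in\F_r$, and since $r$ is odd, $z\in\F_r$.
\end{proof}

\begin{lemma}\label{lem:matchings}
Let $(u_1,a_1),\ldots,(u_4,a_4)$ be vertices. Suppose that, for all $j<k$, the pair $(u_j,a_j),(u_k,a_k)$ is an edge of $G_{i_{jk}}$. Then
\[
i_{12}+i_{34}\equiv i_{13}+i_{24}\equiv i_{14}+i_{23}\pmod m.
\]
\end{lemma}
\begin{proof}
The $u_j$ are distinct, so the products
\[
X:=(u_1-u_2)(u_3-u_4),\qquad Y:=(u_1-u_4)(u_2-u_3),\qquad X+Y=(u_1-u_3)(u_2-u_4)
\]
are nonzero. The formula for $X+Y$ is checked by expanding both sides. Let $\sigma:=a_1+a_2+a_3+a_4$. Adding \eqref{eq:edge} over the two edges of each perfect matching gives
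\begin{align*}
\ind(X)&=(r+1)(i_{12}+i_{34})-\sigma,\\
\ind(Y)&=(r+1)(i_{14}+i_{23})-\sigma,\\
\ind(X+Y)&=(r+1)(i_{13}+i_{24})-\sigma.
\end{align*}
Let $z:=X/Y$. Then $\ind(z)$ and $\ind(1+z)$ are multiples of $r+1$ in $\Z_M$. Since $r+1$ divides $M$, both $z$ and $1+z$ are $(r+1)$-st powers. By Lemma~\ref{lem:ovoid} they lie in $\F_r^*$. By \eqref{eq:subfield}, the three displayed values are therefore equal modulo $M=(r+1)m$, which proves the lemma.
\end{proof}

The levels of the cut decomposition \eqref{eq:cuts} never satisfy this condition.

\begin{proposition}\label{prop:free}
Suppose that $m\ge2L$. For every injective $w:\F_Q\to\{0,1\}^L$, the graph $G_w$ obtained from the lifts $G_1,\ldots,G_L$ of \eqref{eq:edge} is $K_4$-free.
\end{proposition}
\begin{proof}
Suppose that $(u_1,a_1),\ldots,(u_4,a_4)$ form a clique. The $u_j$ are distinct, and we write $\ell_{jk}:=\ell(u_j,u_k)$. A sum of two levels lies between $2$ and $2L$. So the congruences of Lemma~\ref{lem:matchings} are equalities of integers:
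\begin{equation}\label{eq:fourpoint}
\ell_{12}+\ell_{34}=\ell_{13}+\ell_{24}=\ell_{14}+\ell_{23}.
\end{equation}
This condition is symmetric in the four vertices. Let $i$ be the first position in which the words $w(u_1),\ldots,w(u_4)$ do not all agree. After renumbering, the $i$-th bit splits the words in one of two ways.

If it separates $\{1,2\}$ from $\{3,4\}$, then $\ell_{13}+\ell_{24}=2i<\ell_{12}+\ell_{34}$, contrary to \eqref{eq:fourpoint}.

If it separates $\{1\}$ from $\{2,3,4\}$, then $\ell_{12}=\ell_{13}=\ell_{14}=i$, and \eqref{eq:fourpoint} gives $\ell_{34}=\ell_{24}=\ell_{23}$. But three binary words cannot differ pairwise in the same position.
\end{proof}

All that is left is to find primes $r$ for which $r^2+1$ has a divisor of logarithmic size.

\begin{proof}[Proof of Theorem~\ref{thm:k4}]
Let $y:=(N/\log N)^{1/5}$, and let $m$ be the power of $5$ with
\[
30\log_2(2y)\le m<150\log_2(2y).
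\]
Since $2^2\equiv-1\pmod5$, Hensel's lemma gives an integer $c$ with $c^2\equiv-1\pmod m$. By the Siegel--Walfisz theorem \cite[Chapter 22]{Davenport}, if $y$ is large and $m\le(\log y)^2$, then every reduced residue class modulo $m$ contains a prime in $[y,2y]$. Let $r$ be such a prime with $r\equiv c\pmod m$. Then $m$ divides $r^2+1$, and every lift on $\F_Q\times\Z_M$ has
\[
n=r^4(r+1)m=\Theta(r^5\log r)=\Theta(N),\qquad d=r^4-1=\Theta\big((n/\log n)^{4/5}\big).
\]

Let $L:=\lceil3\log_2Q\rceil$. Then $2L\le24\log_2(2y)+2\le m$. By Proposition~\ref{prop:free}, $G_w$ is $K_4$-free for every injective $w$. By Lemma~\ref{lem:gauss} and Theorem~\ref{thm:subst}(b), some such $w$ gives $\lambda\le600\sqrt Q=O(\sqrt d)$.

For the deterministic version, let $w(u)$ be the binary expansion of the position of $u$ in a list of $\F_Q$. Theorem~\ref{thm:subst}(a) gives $\lambda\le L\sqrt Q=O(\sqrt d\log n)$. The prime $r$, the field, the generator $\gamma$ and the table of $\ind$ can all be found by exhaustive search in time polynomial in $N$.
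\end{proof}

\begin{remark}
A better choice of levels cannot remove the logarithmic loss. Suppose that we join the fibers of $u$ and $v$ as in $G_{\ell(u,v)}$, where $\ell$ is now any symmetric integer-valued function. Colour each pair $\{u,v\}\subseteq\F_r^*$ by $\ell(0,u)+\ell(0,v)-\ell(u,v)\bmod m$. If $r-1\ge3\,m!$, then Ramsey's theorem gives a monochromatic triangle, say of colour $c$. Put $a_0:=c(r+1)/2$. By \eqref{eq:subfield}, the vertex $(0,a_0)$ and the three vertices $(u,(r+1)\ell(0,u)-a_0)$, with $u$ in the triangle, form a $K_4$. So every $K_4$-free graph of this form has $m=\Omega(\log r/\log\log r)$.
\end{remark}

\section{Pseudorandom Graphs without Larger Cliques}

We turn to Theorem~\ref{thm:kt}. As in \cite{AK97,BIP20}, adjacency is defined by a bilinear form, in such a way that a forbidden clique would be a basis. Where \cite{BIP20} obtains a contradiction from the discriminant of the form, we obtain one from the trace of a linear map.

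Let $h:=\lceil t/2\rceil\ge2$, let $q$ be a large power of two, and let $\K:=\F_{q^h}$. Write $\Tr:\K\to\F_q$ and $\tr:\K\to\F_2$ for the field traces. Choose $\theta$ with $\K=\F_q(\theta)$ and $\tr(\theta)=1$. This is possible because half of the elements of $\K$ have trace $1$, and at most $2q^{h/2}$ fail to generate $\K$. Define
\[
D:=\{z\in\K:\ \Tr(z)=1,\ \tr(\theta z)=0\}.
\]
Let $\psi(a):=(-1)^{\Tr_{\F_q/\F_2}(a)}$ for $a\in\F_q$. The Fourier expansion of the indicator of $D$ is
\begin{equation}\label{eq:fourier}
{\bf 1}_D(z)=\frac1{2q}\sum_{a\in\F_q}\ \sum_{c\in\F_2}\psi(a)\,(-1)^{\tr((a+c\theta)z)}.
\end{equation}
The $2q$ frequencies $a+c\theta$ are distinct, so $|D|=q^{h-1}/2$.

Let $\Gamma$ be the graph on $\K^2\setminus\{0\}$ in which $x\sim y$ if $\det(x,y)\in D$. This relation is symmetric in characteristic two, and there are no loops because $0\notin D$. Let $\Gamma'$ be the subgraph induced on the neighbours of $(0,1)$.

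\begin{lemma}\label{lem:trace}
The graph $\Gamma$ is $K_{2h}$-free. Consequently, $\Gamma'$ is $K_{2h-1}$-free.
\end{lemma}
\begin{proof}
View $\K^2$ as a space of dimension $2h$ over $\F_q$, with the bilinear form $\beta(x,y):=\Tr(\det(x,y))$. Suppose that $x_1,\ldots,x_{2h}$ is a clique. Its Gram matrix under $\beta$ is $J+I$, and $(J+I)^2=I$ in characteristic two because the order $2h$ is even. So the $x_i$ form a basis, and the dual basis is $x_i^*=\sum_{j\ne i}x_j$.

The $\F_q$-linear map $\Phi(u,v):=(\theta u,0)$ has trace $\Tr(\theta)$. It satisfies $\det(\Phi x,y)+\det(\Phi y,x)=\theta\det(x,y)$. Computing its trace in the basis $(x_i)$, we get
\[
\Tr(\theta)=\sum_i\beta(\Phi x_i,x_i^*)=\sum_{i<j}\big(\beta(\Phi x_i,x_j)+\beta(\Phi x_j,x_i)\big)=\sum_{i<j}\Tr\big(\theta\det(x_i,x_j)\big).
\]
Now apply $\Tr_{\F_q/\F_2}$. The left side becomes $1$, and each term on the right becomes $0$ by the definition of $D$. This is a contradiction.
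\end{proof}

To bound the eigenvalues of $\Gamma$ we use a standard consequence of Weil's theorem.

\begin{theorem}[Weil; see \cite{FW14}]\label{thm:weil}
Let $\F_{q^h}=\F_q(\theta)$. Let $\chi$ be a nontrivial character of $\F_{q^h}^*$, and let $\psi$ be a nontrivial additive character of $\F_q$. Then $\big|\sum_{a\in\F_q}\psi(a)\chi(a+\theta)\big|\le h\sqrt q$.
\end{theorem}

\begin{lemma}\label{lem:even}
The graph $\Gamma$ is a $(q^{2h}-1,\ d,\ (h+1)\sqrt d)$-graph with $d=q^{2h-1}/2$.
\end{lemma}
\begin{proof}
Choose a nonzero vector $e_u$ on each of the $|\K|+1$ lines $u$ through the origin of $\K^2$. For a character $\chi$ of $\K^*$, consider the functions of the form $F(be_v)=f(v)\chi(b)$. These spaces form an orthogonal decomposition of all functions on the vertex set. The adjacency matrix $A$ acts on them by
\[
(AF)(ae_u)=\bar\chi(a)\Big(\sum_{z\in D}\chi(z)\Big)\sum_{v\ne u}\bar\chi(\det(e_u,e_v))f(v).
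\]
The trivial character contributes the simple eigenvalue $|D||\K|=d$ and the eigenvalue $-|D|$, and $|D|\le\sqrt d$.

Let $\chi$ be nontrivial, and set $\chi(0):=0$. For $u\ne u'$, the ratio $\det(e_u,e_v)/\det(e_{u'},e_v)$ takes every value in $\K^*$ once as $v$ ranges over the other lines. So the matrix $(\bar\chi(\det(e_u,e_v)))_{u,v}$ has orthogonal rows, and its norm is $\sqrt{|\K|}$. By \eqref{eq:fourier} and the evaluation of Gauss sums over $\K$,
\[
\Big|\sum_{z\in D}\chi(z)\Big|=\frac{\sqrt{|\K|}}{2q}\,\Big|\sum_{a\in\F_q}\psi(a)\bar\chi(a)+\sum_{a\in\F_q}\psi(a)\bar\chi(a+\theta)\Big|\le\frac{(h+1)\sqrt{|\K|}}{2\sqrt q}.
\]
Here the first sum is a Gauss sum over $\F_q$, of modulus at most $\sqrt q$, and the second is bounded by Theorem~\ref{thm:weil}. Thus $A$ maps the space of $\chi$ into the space of $\bar\chi$ with norm at most $(h+1)|\K|/(2\sqrt q)\le(h+1)\sqrt d$.
\end{proof}

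\begin{lemma}\label{lem:odd}
The graph $\Gamma'$ is a $(q^{2h-1}/2,\ d,\ (h+1)\sqrt d)$-graph with $d=|D|^2=q^{2h-2}/4$.
\end{lemma}
\begin{proof}
The neighbours of $(0,1)$ are the vectors $(z,zs)$ with $z\in D$ and $s\in\K$. In the coordinates $(z,s)$, two of them are adjacent exactly when $zz'(s+s')\in D$. For $\xi\in\K$, the adjacency matrix preserves the space of functions $f(z)(-1)^{\tr(\xi s)}$. It acts on $f$ by the real symmetric matrix
\[
A_\xi(z,z')=\sum_{y\in D}(-1)^{\tr(\xi y/(zz'))},\qquad z,z'\in D.
\]
For $\xi=0$ this is $|D|J$, which has the simple eigenvalue $|D|^2$ and otherwise the eigenvalue $0$.

Let $\xi\ne0$, fix $z$, and put $\eta:=\xi/z$. By \eqref{eq:fourier}, $A_\xi(z,z')=0$ unless $\eta/z'\in\F_q\cup(\theta+\F_q)$. If $z'=\eta/a$ with $a\in\F_q^*$, then $\Tr(z')=1$ forces $a=\Tr(\eta)$. If $z'=\eta/(a+\theta)$ with $a\in\F_q$, then $\Tr(z')=1$ reads
\[
\sum_{i=0}^{h-1}\frac{\eta^{q^i}}{a+\theta^{q^i}}=1.
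\]
Clearing denominators gives a monic equation of degree $h$ in $a$. So each row of $A_\xi$ has at most $h+1$ nonzero entries, each of absolute value at most $|D|$. Since $A_\xi$ is symmetric, $\norm{A_\xi}\le(h+1)|D|=(h+1)\sqrt d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kt}]
Take $\Gamma$ if $t=2h$, and $\Gamma'$ if $t=2h-1$. The graph is $K_t$-free by Lemma~\ref{lem:trace}, and it has the stated parameters by Lemmas~\ref{lem:even} and~\ref{lem:odd}.
\end{proof}

\end{document}
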